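\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\pa}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calN}{\mathcal{N}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Discretely self-similar blowup for NLS]{Discretely self-similar blowup for the focusing NLS: spiraling multi-bump profiles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $i\pa_tu+\Delta u+|u|^{p-1}u=0$ on $\RR^2$ with $p>3$ close to $3$. For each $N\ge5$ we construct a finite energy solution made of $N$ bumps, which collapse to a point along logarithmic spirals. It is discretely self-similar but not self-similar. We deduce that some smooth compactly supported data blow up at the type I rate without being asymptotically self-similar. To our knowledge, these are the first such singularities for a pure power Schr\"odinger equation. The rotation speed is selected by the ratio of two exponentially small fluxes, of mass and of angular momentum, which we compute as residues of the Mehler kernel.
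\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Setting and background}
This paper concerns the planar focusing equation
\begin{equation}\label{NLS}\tag{NLS}
i\pa_tu+\Delta u+|u|^{p-1}u=0,\qquad x\in\RR^2,
\end{equation}
whose critical Sobolev exponent is $s_c=1-\frac2{p-1}$. We assume $0<s_c\ll1$. A blowup at time $T$ is of type I if $\|\nabla u(t)\|_{L^2}\sim(T-t)^{-\frac{1-s_c}2}$, which is the rate suggested by scaling.

\medskip\noindent\textit{Self-similar profiles.}
Numerical and formal studies describe type I blowup of mass-supercritical NLS by a profile that is stationary, up to a phase, in similarity variables \cite{SS}. For small $s_c$, Merle--Rapha\"el--Szeftel \cite{MRS} found an open set of type I solutions, and Bahri--Martel--Rapha\"el \cite{BMR} constructed an exact profile near the ground state. Profiles for the cubic equation in real dimension close to $2$ were obtained earlier in \cite{KL,RK}; these include the multi-ring profiles computed in \cite{BCR}. For larger $s_c$ we refer to \cite{DS,DF,DL}, and for the defocusing equation to \cite{BCGS}. Li \cite{Li} showed that admissible profiles are stable with finite codimension, and are therefore attained by $H^1$ solutions. All the profiles just mentioned are radial and stationary.

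\medskip\noindent\textit{Is type I blowup always self-similar?}
For the semilinear heat equation, the monotonicity formula of Giga--Kohn \cite{GK} forces every rescaled limit of a type I solution to be stationary. No such formula is known for \eqref{NLS}. The simplest alternative is a periodic orbit of the renormalized flow, that is, a \textit{discretely self-similar} solution; see the survey \cite{EF}. Such solutions govern critical gravitational collapse \cite{Ch,RT}. Tao \cite{Tao} produced them for a Schr\"odinger \textit{system} whose nonlinearity is designed for the purpose. For the scalar equation with a power nonlinearity, as far as we know, no example has been found and no obstruction has been proved.

\subsection{Main result}
We show that such solutions exist. Let $O_\theta$ be the rotation by the angle $\theta$, and let $\pa_\varphi=x_1\pa_2-x_2\pa_1$. For $b>0$ and $\mu\in\RR$, the function
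\begin{equation}\label{ansatz}
u_*(t,x)=\lambda^{-\frac2{p-1}-\frac ib}\,\Phi\Big(O_{\mu\log\lambda}\frac x\lambda\Big),\qquad \lambda=\lambda(t)=\sqrt{1-2bt},
\end{equation}
solves \eqref{NLS} for $t<T:=\frac1{2b}$ if and only if
\begin{equation}\label{profile}
\Delta\Phi-\Phi+ib\,(1-s_c+x\cdot\nabla-\mu\pa_\varphi)\Phi+|\Phi|^{p-1}\Phi=0 .
\end{equation}
Let $Q$ be the positive radial $H^1$ solution of $\Delta Q-Q+Q^3=0$, and set $\kappa=\int Q^3e^{x_1}dx$. We write $I_n$ for the modified Bessel functions.

\begin{theorem}[Spiraling profiles]\label{thm1}
Let $N\ge5$ and $\omega=e^{2\pi i/N}$. There is $s^*(N)>0$ such that for every $s_c\in(0,s^*(N))$ there are $b>0$, $\mu<0$, $R>0$ and a solution $\Phi\in C^2\cap L^3\cap L^\infty$ of \eqref{profile} with $\nabla\Phi\in L^2$, satisfying $\Phi(O_{2\pi/N}x)=\omega\Phi(x)$ and
\begin{equation}\label{shape}
\Big\|e^{i\frac{b|x|^2}4}\Phi-\sum_{j=0}^{N-1}\omega^jQ(\cdot-\xi_j)\Big\|_{L^3\cap L^6}\le b,\qquad \xi_j=O_{2\pi j/N}(R,0).
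\end{equation}
As $s_c\to0$ we have $b\to0$, $R\to\infty$ and
\begin{align}
s_c&=(1+o(1))\frac{\kappa^2I_0(2R)}{4\|Q\|_{L^2}^2}\,b^{-1}e^{-\frac\pi b},\label{law1}\\
b^2R\,\|Q\|_{L^2}^2&=(1+o(1))\,8\kappa\sin\tfrac\pi N\cos\tfrac{2\pi}N\,Q\big(2R\sin\tfrac\pi N\big),\label{law2}\\
\mu&=-(1+o(1))\frac{4\sin\frac\pi N\sin\frac{2\pi}N}{\pi\sqrt{\cos\frac\pi N}}\,e^{-2R(1-\cos\frac\pi N)}.\label{law3}
\end{align}
\end{theorem}

\begin{theorem}[Type I blowup without a self-similar limit]\label{thm2}
Let $s_c,b,\mu,\Phi$ be as in Theorem \ref{thm1}. There are $u_0\in C_c^\infty(\RR^2)$ and $\gamma>0$ such that the $H^1$ solution of \eqref{NLS} with $u(0)=u_0$ exists on $[0,T)$ and has the form
\[
u(t,x)=\lambda^{-\frac2{p-1}-\frac ib}\,\big(\Phi+\varepsilon(t)\big)\Big(O_{\mu\log\lambda}\frac x\lambda\Big),\qquad \|\varepsilon(t)\|_{L^4}+\|\nabla\varepsilon(t)\|_{L^2}=O(\lambda^\gamma).
\]
In particular $u$ has a type I blowup at $T$, and $\lambda^{\frac2{p-1}}|u(t,\lambda\,\cdot)|$ does not converge as $t\to T$. Its limit points in $L^4$ are all the rotations of the nonradial function $|\Phi|$.
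\end{theorem}

\noindent\textit{Comments on Theorems \ref{thm1} and \ref{thm2}.}

\medskip\noindent\textit{1. Discrete self-similarity.}
With $\Lambda=e^{-2\pi/(N|\mu|)}$, the symmetry of $\Phi$ gives
\[
\Lambda^{\frac2{p-1}+\frac ib}\,u_*\big(T-\Lambda^2(T-t),\Lambda x\big)=\omega\,u_*(t,x).
\]
Since $\mu\neq0$ and $|\Phi|$ is not radial, $|u_*|$ is not invariant under all scalings. The periodic orbit is a rotating wave: it becomes stationary in a frame that turns infinitely many times before $T$. An ansatz of this kind was proposed by G.~Perelman for the Navier--Stokes equations; see \cite{BT}. We treat only dimension two, and we do not expect these solutions to be stable.

\medskip\noindent\textit{2. Related configurations.}
The closest earlier construction is that of Martel--Rapha\"el \cite{MaR}, in which interacting bubbles of the planar cubic equation collapse from the vertices of a regular polygon. That blowup is mass-critical and faster than the pseudo-conformal rate. Polygonal solutions of elliptic equations appear in \cite{WY}. Soliton clusters with a staircase phase were studied in optics \cite{DK}, where they rotate because of their angular momentum. Our clusters rotate for a different reason, and in the direction opposite to the phase winding.

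\medskip\noindent\textit{3. Difficulties and novelties.}
The projected problem is solved by Lyapunov--Schmidt reduction, as in \cite{FW,WY}. The difficulty is the equation associated with rotations, which holds to all orders in $b$ for every small $\mu$. It is well known that $s_c$ is determined by an exponentially small mass flux \cite{SS,MeR,BMR}. We show that $\mu$ is determined by the angular momentum carried by this flux. The tails of neighboring bumps interfere, so the radiation of a non-rotating cluster carries angular momentum of one sign. Rotation changes the tunneling rate of the $m$-th angular mode by a factor $e^{\pi\mu m}$, and this restores the balance.

\subsection{Outline of proof}

\noindent\underline{\textbf{Step 0. Setup.}}
We write $s=s_c$ and $P=e^{ib|x|^2/4}\Phi$. Then \eqref{profile} becomes
\begin{equation}\label{Peq}
\calA_sP=F(P):=|P|^{p-1}P,\qquad \calA_\sigma:=-\Delta+1-\frac{b^2|x|^2}4+ib\mu\pa_\varphi+ib\sigma .
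\end{equation}
The exponent $s$ is fixed, and $(b,\mu,R)$ are unknowns.

\medskip\noindent\underline{\textbf{Step 1. Linear analysis.}}
In Part \ref{part1} we construct the outgoing inverse of $\calA_\sigma$ and compare it with $(1-\Delta)^{-1}$ in exponentially weighted spaces. We then compute its imaginary part, which has size $e^{-\pi/b}$, by moving the time integral into the complex plane.

\medskip\noindent\underline{\textbf{Step 2. Nonlinear analysis.}}
In Part \ref{part2} we solve \eqref{Peq} up to three Lagrange multipliers. We cancel them using the balance of radial force, mass and angular momentum. A stable manifold argument then gives compactly supported data.

\subsection{Notations}
\begin{itemize}
\item $N\ge5$ is fixed. Before Section \ref{sec7}, implicit constants and the exponents $C$ depend only on $N$. The symbol $o(1)$ refers to $s\to0$, uniformly in the other parameters.
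\item $\la f,g\ra=\int f\bar g\,dx$ and $L=-i\pa_\varphi$.
\item $F_3(z)=|z|^2z$. The derivatives $F'$, $F_3'$ are $\RR$-linear maps of $\CC$.
\item A function is \textit{symmetric} if $f(O_{2\pi/N}x)=\omega f(x)$.
\item $\chi(x)=\chi_0(b|x|)$ is a smooth cutoff, equal to $1$ for $|x|\le1.2/b$ and to $0$ for $|x|\ge1.25/b$.
\end{itemize}

\part{Preparation}\label{part1}

\section{Preliminaries}

We use two classical facts about the ground state \cite{Kw,We,CGNT}. First, $Q(r)=(c+o(1))r^{-1/2}e^{-r}$ with $c>0$, and $Q'(r)/Q(r)\to-1$, as $r\to\infty$. Second, the kernel of $1-\Delta-F_3'(Q)$ in $H^1(\RR^2;\CC)$ is the real span of
\[
z_0=iQ,\qquad z_1=\pa_1Q,\qquad z_2=\pa_2Q.
\]

Let $R_b$ be the solution of \eqref{law2} with $o(1)$ replaced by $0$. It exists and is unique because $\cos\frac{2\pi}N>0$ and $Q$ decreases. The parameters range over the box
\begin{equation}\label{box}
3\le b|\log s|\le3.2,\qquad -b^{1/N}\le\mu\le0,\qquad |R-R_b|\le1 .
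\end{equation}
Thus $e^{-3.2/b}\le s\le e^{-3/b}$. Set
\[
D=2R\sin\tfrac\pi N,\qquad \eta=e^{-2R(1-\cos\frac\pi N)}=e^{-D\tan\frac\pi{2N}},\qquad \delta=b^{1+\frac1{2N}} .
\]
Since $\frac1N<2\tan\frac\pi{2N}<\frac23$, we have
\begin{equation}\label{sizes}
R\sim|\log b|,\qquad Q(D)\sim b^2R,\qquad e^{-D}=b^{2+o(1)},\qquad b^{2/3}\ll\eta\ll b^{1/N}.
\end{equation}

With $Q_j=Q(\cdot-\xi_j)$, define the symmetric functions
\[
U=\sum_j\omega^jQ_j,\qquad f_0=\sum_j\omega^jQ_j^3=(1-\Delta)U,\qquad Z_l=\sum_j\omega^j(Q^2z_l)(O_{-2\pi j/N}x-\xi_0).
\]
Let $d(x)=\min_j|x-\xi_j|$ and
\[
w=\exp\Big(\tfrac34\min\{d,\,1.1/b\}\Big),\qquad \sup w=e^{\beta/b},\qquad \beta=0.825 .
\]
The inequality $4\beta>\pi$ will be needed in Lemma \ref{flux}. We use the norms
\[
\|v\|_X=\|wv\|_{L^3\cap L^6},\qquad \|f\|_Y=\|w^2f\|_{L^{6/5}\cap L^{3/2}} .
\]
Then $\|U\|_X+\|f_0\|_Y+\|Z_l\|_Y\lesssim1$. By H\"older's inequality,
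\begin{equation}\label{multi}
\|w^3v_1\cdots v_n\|_{L^{6/5}\cap L^{3/2}}\lesssim\|v_1\|_X\cdots\|v_n\|_X,\qquad n=3,4.
\end{equation}
The coefficients of $\calA_\sigma$ are uniformly bounded for $|x|\le3/b$. Hence, for $|x|\le2/b$ and $\sigma\in\{0,s\}$, interior elliptic regularity gives
\begin{equation}\label{local}
\|v\|_{W^{1,6}(B_1(x))}\lesssim\|v\|_{W^{2,3/2}(B_1(x))}\lesssim\|v\|_{L^3(B_2(x))}+\|\calA_\sigma v\|_{L^{3/2}(B_2(x))}.
\end{equation}

\section{The outgoing resolvent}

The operator $i\Delta-b(1+x\cdot\nabla-\mu\pa_\varphi)$ generates the unitary group
\begin{equation}\label{group}
S(\tau)g(x)=e^{-b\tau}\big(e^{it(\tau)\Delta}g\big)\big(e^{-b\tau}O_{b\mu\tau}x\big),\qquad t(\tau)=\frac{1-e^{-2b\tau}}{2b},
\end{equation}
and $e^{-i\tau\calA_0}=e^{-i\tau}e^{ib|x|^2/4}S(\tau)e^{-ib|x|^2/4}$. Write $r=|x|$, $r'=|x'|$, and let $\vartheta$ be the polar angle of $x$ minus that of $x'$. Inserting the free Schr\"odinger kernel, we find that $e^{-i\tau\calA_0}$ has the Mehler kernel
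\begin{equation}\label{mehler}
\frac{b\,e^{E(b\tau)}}{4\pi i\sinh(b\tau)},\qquad E(z)=-\frac{iz}b+\frac{ib\big[(r^2+r'^2)\cosh z-2rr'\cos(\vartheta+\mu z)\big]}{4\sinh z}.
\end{equation}
Interpolation between $L^1\to L^\infty$ and $L^2\to L^2$ yields
\begin{equation}\label{disp}
\|S(\tau)\|_{L^{q'}\to L^q}\le\Big(\frac b{\sinh b|\tau|}\Big)^{1-\frac2q},\qquad 2\le q\le\infty.
\end{equation}
For $\sigma\in\{0,s\}$ we define
\[
G_\sigma=i\int_0^\infty e^{b\sigma\tau}e^{-i\tau\calA_0}\,d\tau,\qquad G_*=(1-\Delta)^{-1}.
\]
These operators commute with rotations. By \eqref{disp}, for $3\le q\le6$,
\begin{equation}\label{rough}
\|G_\sigma\|_{L^{q'}\to L^q}\lesssim b^{-1},\qquad \|G_s-G_0\|_{L^{q'}\to L^q}\lesssim sb^{-1}.
\end{equation}
On $C_c^\infty$, integration in $\tau$ shows that $G_\sigma$ is a two-sided inverse of $\calA_\sigma$. By density, $\calA_\sigma G_\sigma f=f$ for $f\in L^{3/2}$, and $G_\sigma\calA_\sigma v=v$ for compactly supported $v\in W^{2,3/2}$. Density and dominated convergence also show that $G_\sigma:L^{q'}\to L^q$ is strongly continuous in $(b,\mu)$.

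\begin{lemma}[Weighted bounds]\label{weighted}
We have $\|G_*\|_{Y\to X}\lesssim1$ and $\|G_\sigma-G_*\|_{Y\to X}\lesssim\delta$.
\end{lemma}

\begin{proof}
Let $\|f\|_Y=1$.

\underline{1. Agmon estimates.} If $\varpi\ge1$ is bounded and $|\nabla\log\varpi|\le a$, then
\[
\Re\la-\Delta v,\varpi^2v\ra\ge\|\nabla(\varpi v)\|_{L^2}^2-a^2\|\varpi v\|_{L^2}^2,\qquad v\in H^1.
\]
Take $\varpi=w^{5/4}$ and $a=\frac{15}{16}$. Since $H^1\subset L^3\cap L^6$, the function $v_*=G_*f$ satisfies
\begin{equation}\label{ag1}
\|w^{5/4}v_*\|_{H^1}\lesssim1 .
\end{equation}
This proves the first bound. Next, consider the truncated operator
\[
\calA^\flat=1-\Delta+ib\sigma+\mathbf 1_{\{|x|<1.3/b\}}\Big(-\frac{b^2|x|^2}4+ib\mu\pa_\varphi\Big).
\]
Its first order coefficient is $O(\mu)=o(1)$, and $1-(\frac34)^2-\frac{1.3^2}4>0$. So $\calA^\flat:H^1\to H^{-1}$ is invertible by Lax--Milgram. Moreover, for every $\varpi$ as above with $a=\frac34$,
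\begin{equation}\label{ag2}
\|\varpi v\|_{H^1}\lesssim\|\varpi\calA^\flat v\|_{L^{3/2}+L^2}.
\end{equation}

\underline{2. Parametrix.} Let $v=(\calA^\flat)^{-1}f$. The weight $\varpi=\exp(\frac34\min\{d,1.15/b\})$ is at most $w^2$. Hence \eqref{ag2} gives $\|v\|_{H^1(|x|>1.2/b)}\lesssim e^{-0.86/b}$. From $\calA_\sigma(\chi v)=\chi f-[\Delta,\chi]v$ we get
\[
G_\sigma f=\chi v+G_\sigma\big((1-\chi)f+[\Delta,\chi]v\big).
\]
By \eqref{rough}, the last term has $X$ norm $\lesssim b^{-C}e^{(\beta-0.86)/b}\ll\delta$.

\underline{3. Comparison.} We have $\calA^\flat(v-v_*)=(1-\Delta-\calA^\flat)v_*$. Also $|x|^kw^{-1/4}\lesssim R^k$ for $|x|<1.3/b$ and $k=1,2$. Thus \eqref{ag1} and \eqref{ag2} imply
\[
\|w(v-v_*)\|_{H^1}\lesssim b^2R^2+b|\mu|R+bs\lesssim\delta .
\]
Finally, $\|(1-\chi)v_*\|_X\lesssim e^{-\beta/(4b)}$ by \eqref{ag1}.
\end{proof}

\section{The radiation kernel}

Define
\[
A=r^2+r'^2+2rr'\cos(\vartheta-i\pi\mu),\qquad I(x,x')=I_0(\sqrt A)=\sum_{n\ge0}\frac{(A/4)^n}{(n!)^2}.
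\]
When $L$ is applied to a kernel, it acts in the variable $x$.

\begin{lemma}[Imaginary part of the resolvent]\label{kernel}
There is a smooth kernel $\Pi$ such that, for $k=0,1$ and compactly supported $f\in L^{3/2}$,
\begin{equation}\label{imG}
\Im\la L^kG_0f,f\ra=\frac14e^{-\frac\pi b}\iint L^k\Pi(x,x')f(x')\overline{f(x)}\,dx\,dx' .
\end{equation}
Moreover, with $d=d(x)$ and $d'=d(x')$,
\begin{align}
|L^kI|&\lesssim R^Ce^{2R}e^{1.3(d+d')}&&\text{for all }x,x',\label{Ibd}\\
|L^k(\Pi-I)|&\lesssim bR^Ce^{2R}e^{1.3(d+d')}&&\text{for }d,d'\le1.1/b.\label{Pibd}
\end{align}
\end{lemma}

\begin{proof}
\underline{1. Contour integral.} By \eqref{local} and \eqref{rough}, it suffices to prove \eqref{imG} for $f\in C_c^\infty$. The group $e^{-i\tau\calA_0}$ is unitary and commutes with $L$, so
\[
\Im\la L^kG_0f,f\ra=\frac12\int_\RR\la e^{-i\tau\calA_0}f,L^kf\ra\,d\tau .
\]
The kernel \eqref{mehler} is holomorphic in $z=b\tau\in\CC\setminus i\pi\mathbb Z$. It decays exponentially as $|\Re z|\to\infty$ in horizontal strips, locally uniformly in $x,x'$. Near $z=0$ we have $E(z)=\frac{ib|x-x'|^2}{4z}+O(1)$, and $\Re(i/z)<0$ for $\Im z<0$. By dominated convergence, a small half-circle below $0$ contributes nothing in the limit. We may therefore move the contour down, and \eqref{imG} holds with
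\[
\Pi=\frac{e^{\pi/b}}{2\pi i}\int_{\Im z=-\pi/2}\frac{e^{E(z)}}{\sinh z}\,dz .
\]

Now move the contour to $\Im z=-\frac{3\pi}2$. On that line $\coth z$ is real and $|\sinh z|=\cosh\Re z$. Its contribution to $L^k\Pi$ is therefore
\[
O\big(e^{-\frac\pi{2b}}(1+brr')e^{0.6\,brr'}\big).
\]
This is acceptable in \eqref{Pibd}, because there $brr'\le0.6(r+r')$. The remaining contribution is a loop around $z=-i\pi$. Setting $z=-i\pi+b\zeta$, it equals
\begin{equation}\label{loop}
\frac1{2\pi i}\oint_{|\zeta|=\rho}e^{E_1(\zeta)}\frac{b\,d\zeta}{\sinh b\zeta},
\end{equation}
where the circle is positively oriented and
\[
E_1=-i\zeta+\frac i{4\zeta}\Big[(r^2+r'^2)\,b\zeta\coth b\zeta+2rr'\cos(\vartheta-i\pi\mu+b\mu\zeta)\frac{b\zeta}{\sinh b\zeta}\Big].
\]
On the other hand, expanding the exponential gives
\begin{equation}\label{loop0}
I=\frac1{2\pi i}\oint_{|\zeta|=\rho}e^{E_0(\zeta)}\frac{d\zeta}\zeta,\qquad E_0=-i\zeta+\frac{iA}{4\zeta}.
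\end{equation}

\underline{2. Estimates.} We choose $\rho=1+\frac{r+r'}2$. Then $|E_0|\le(1+\cosh\pi\mu)\rho$ and $|LE_0|\lesssim\rho$. Note also that $r+r'\le2R+d+d'$.

Suppose first that $\rho\le R^2$. Then $|E_0|\le r+r'+3$, and
\[
|E_1-E_0|+|L(E_1-E_0)|+\Big|\frac{b\zeta}{\sinh b\zeta}-1\Big|\lesssim b^2\rho^3+b|\mu|\rho^2\lesssim bR^4 .
\]
Both bounds follow from \eqref{loop} and \eqref{loop0}.

Suppose now that $\rho>R^2$. Then $d+d'\ge1.98\rho$, and so $\rho e^{2.5\rho}\lesssim be^{1.3(d+d')}$. This bounds $L^kI$ by the right-hand side of \eqref{Pibd}. If moreover $d,d'\le1.1/b$, then $b\rho\le1.12$. For $|z|\le1.12$, comparison of Taylor coefficients gives
\[
|z\coth z|\le2-|z|\cot|z|\le\tfrac32,\qquad \Big|\frac z{\sinh z}\Big|\le\frac{|z|}{\sin|z|}\le\tfrac54 .
\]
Hence $|E_1|\le2.5\rho$ and $|LE_1|\lesssim\rho$, so \eqref{loop} and its angular derivative obey the same bound.
\end{proof}

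\begin{lemma}[Radiation of the polygon]\label{polygon}
Let $m_k=\iint L^kI(x,x')f_0(x')\overline{f_0(x)}\,dx\,dx'$. Then
\[
m_0=(1+o(1))N\kappa^2I_0(2R),\qquad \frac{m_1}{m_0}=(1+o(1))\frac{\pi R}2\mu+(1+o(1))\,a_NR\eta,
\]
where $a_N=2\sin\frac\pi N\sin\frac{2\pi}N\,(\cos\frac\pi N)^{-1/2}>0$.
\end{lemma}

\begin{proof}
For real $\theta$, the function $I_0(|O_\theta x+x'|)$ solves $\Delta h=h$ in each variable. By analytic continuation to $\theta=-i\pi\mu$, so does $I$, and hence so does $LI$. The mean of such a function $h$ over the circle $|x-\xi|=\varrho$ is $I_0(\varrho)h(\xi)$. Thus $\int Q_j^3h=\kappa h(\xi_j)$, where the integrals converge by \eqref{Ibd}. For $r=r'=R$ we have $A=4R^2\cos^2\frac{\vartheta-i\pi\mu}2$. With $\theta_j=\frac{\pi j}N-\frac{i\pi\mu}2$ and $-\frac N2<j\le\frac N2$, this gives
\[
m_0=N\kappa^2\sum_j\omega^{-j}I_0(2R\cos\theta_j),\qquad m_1=N\kappa^2\sum_j\omega^{-j}\,iR\sin\theta_j\,I_1(2R\cos\theta_j).
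\]
Recall that $R\mu\to0$. Also, for $n=0,1$, we have $I_n(y+o(1))=(1+o(1))(2\pi y)^{-1/2}e^y$ as $y\to+\infty$. So the term $j=0$ dominates $m_0$.

In the sum for $m_1$, the term $j=0$ equals $R\sinh\frac{\pi\mu}2\,I_1(2R\cosh\frac{\pi\mu}2)$. Since $i(\omega^{-1}-\omega)=2\sin\frac{2\pi}N$, the terms $j=\pm1$ add up to
\[
(1+o(1))\,2R\sin\tfrac\pi N\sin\tfrac{2\pi}N\,I_1\big(2R\cos\tfrac\pi N\big).
\]
The other terms are $O(Re^{2R\cos(2\pi/N)})$, which is of lower order than this.
\end{proof}

\part{Application}\label{part2}

\section{The projected problem}

All functions in this section are symmetric. Let $\calL=1-\Delta-F_3'(U)$.

\begin{lemma}\label{linear}
For $h\in H^{-1}$ there is a unique $(v,c)\in H^1\times\RR^3$ such that
\[
\calL v=h+\sum_lc_lZ_l,\qquad \Re\la v,Z_l\ra=0\quad(l=0,1,2).
\]
It satisfies $\|v\|_{H^1}+|c|\lesssim\|h\|_{H^{-1}}$.
\end{lemma}

\begin{proof}
The problem is Fredholm of index zero, so it suffices to prove the bound. Suppose that it fails along a sequence with $R\to\infty$, $\|v\|_{H^1}+|c|=1$ and $h\to0$. The matrix $\Re\la Q^2z_l,z_{l'}\ra$ is diagonal and positive. Testing the equation with $z_l(\cdot-\xi_0)$ therefore gives $c\to0$. Any weak limit of $v(\cdot+\xi_0)$ lies in the span of the $z_l$ and is orthogonal to each $Q^2z_l$, so it vanishes. By symmetry the same holds at every $\xi_j$. Hence $F_3'(U)v\to0$ in $L^2$, and the equation gives $v\to0$ in $H^1$. This is a contradiction.
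\end{proof}

\begin{proposition}\label{projected}
For $(b,\mu,R)$ in \eqref{box} there are $f\in Y$ and $c\in\RR^3$, depending continuously on the parameters, such that $P=G_sf$ satisfies
\begin{equation}\label{proj}
\calA_sP=f=F(P)+\sum_lc_lZ_l,\qquad \|f-f_0\|_Y+\|P-U\|_X+|c|\lesssim\delta .
\end{equation}
Moreover, $\|w^3f\|_{L^{6/5}\cap L^{3/2}}\lesssim1$.
\end{proposition}

\begin{proof}
For $h\in Y$, take $(v,c)$ from Lemma \ref{linear} and put $\mathcal Th=h+F_3'(U)v+\sum c_lZ_l$. Then $v=G_*\mathcal Th$. Since $w^2|U|^2\lesssim e^{-d/2}$, the operator $\mathcal T$ is uniformly bounded on $Y$. The function $f=f_0+g$ solves the equation in \eqref{proj} provided that
\[
g=\mathcal T\calN(g),\qquad \calN(g):=F\big(G_s(f_0+g)\big)-f_0-F_3'(U)G_*g .
\]

The distance from $x$ to the second closest vertex is at least $\max\{d,D-d\}$, and hence at least $0.7D-0.4d$. Therefore $w^2|F_3(U)-f_0|\lesssim e^{-0.7D}e^{-0.1d}$, and $\|F_3(U)-f_0\|_Y\ll\delta$ by \eqref{sizes}. Since $p-3\sim s$, we also have
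\[
|F(U)-F_3(U)|\lesssim s|U|^{5/2},\qquad |F'(U)-F_3'(U)|\lesssim s|U|^{3/2},\qquad |F''(z)|\lesssim|z|+|z|^2 .
\]
Combine these bounds with \eqref{multi}, Lemma \ref{weighted} and $G_*f_0=U$. For $\|g\|_Y,\|\tilde g\|_Y\le1$, we obtain
\[
\|\calN(0)\|_Y\lesssim\delta,\qquad \|\calN(g)-\calN(\tilde g)\|_Y\lesssim(\delta+\|g\|_Y+\|\tilde g\|_Y)\|g-\tilde g\|_Y .
\]
So $\mathcal T\calN$ is a contraction on a ball of fixed small radius, and its fixed point satisfies $\|g\|_Y\lesssim\delta$. The other bounds follow from Lemmas \ref{weighted} and \ref{linear} and from \eqref{multi}.

For fixed $s$, the weight $w$ is bounded and depends continuously on the parameters in $L^\infty$. For fixed $g$, the map $(b,\mu,R)\mapsto\mathcal T\calN(g)$ is continuous, by strong continuity of $G_s$. The uniform contraction principle gives continuity of $f$, and then of $P$ and $c$.
\end{proof}

\section{Selection of the parameters}

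Let $P,f,c$ be given by Proposition \ref{projected}, and write $v=P-U$.

\subsection{Radial force}

\begin{lemma}\label{force}
We have
\[
c_1\|Q\pa_1Q\|_{L^2}^2=\frac{b^2R}4\|Q\|_{L^2}^2-2\kappa\sin\tfrac\pi N\cos\tfrac{2\pi}N\,Q(D)+o(b^2R).
\]
\end{lemma}

\begin{proof}
We rewrite \eqref{proj} as
\[
\sum_lc_lZ_l=\big(f_0-F_3(U)\big)-\frac{b^2|x|^2}4P+\calL v+ib\mu\pa_\varphi P+ibsP-\big(F(P)-F_3(U)-F_3'(U)v\big),
\]
and take the real scalar product with $\pa_1Q_0$. For $j\ne k$, the product $Q_jQ_k$ is $O(e^{-0.9D})$ in $L^1\cap L^\infty$, and $e^{-0.9D}\ll\delta$. So the left-hand side gives $c_1\|Q\pa_1Q\|_{L^2}^2+O(\delta^2)$.

The last four terms on the right contribute $O(\delta^2+s)=o(b^2R)$. For $\calL v$, this holds because $\calL\pa_1Q_0=O(e^{-0.9D})$ in $L^{3/2}$. For the rotation term, it holds because $Q_0$ is real and $b|\mu|R\le\delta$. The potential term gives
\[
-\frac{b^2}4\int|x|^2Q_0\pa_1Q_0+O(b^2R^2\delta)=\frac{b^2R}4\|Q\|_{L^2}^2+o(b^2R).
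\]

It remains to expand $f_0-F_3(U)$. A monomial $Q_jQ_kQ_l$ in this expansion contributes $O(e^{-1.8D})$ unless it has the form $Q_0^2Q_j$ with $j\ne0$. Those monomials contribute
\[
-\sum_{j\ne0}\cos\tfrac{2\pi j}N\int3Q_0^2\,\pa_1Q_0\,Q_j=\sum_{j\ne0}\cos\tfrac{2\pi j}N\int Q_0^3\,\pa_1Q_j .
\]
For a unit vector $\mathbf e$, dominated convergence gives
\[
\int Q^3(y)\nabla Q(y+D\mathbf e)\,dy=-\kappa Q(D)(\mathbf e+o(1)).
\]
For the two neighbors $j=\pm1$, the vector $\mathbf e=(\xi_0-\xi_j)/D$ has first component $\sin\frac\pi N$. The other vertices contribute $o(Q(D))$.
\end{proof}

\subsection{Mass and angular momentum}
For $k=0,1$, define the real numbers
\[
M_k=\la\chi P,L^kP\ra,\qquad \Gamma_k=\Im\Big\la\chi\sum_lc_lZ_l,\,L^kP\Big\ra .
\]
They are continuous in the parameters, by \eqref{local}. The same estimate gives $\|P\|_{H^1(B_1(x))}\lesssim w(x)^{-1}$ for $|x|\le2/b$. Each $Q_j$ is real, so $\la\chi Q_j,LQ_j\ra=0$. Summing over unit discs and using $\|v\|_X\lesssim\delta$, we get
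\begin{equation}\label{MJ}
M_0=N\|Q\|_{L^2}^2+o(1),\qquad |M_1|\lesssim Re^{-0.9D}+\int\chi|x||v|\big(|\nabla P|+|\nabla U|\big)\lesssim R\delta\le b .
\end{equation}

\begin{lemma}[Flux identities]\label{flux}
For $k=0,1$,
\[
\Gamma_k=bsM_k-\frac14e^{-\frac\pi b}\big(m_k+O(bR^Ce^{2R})\big).
\]
\end{lemma}

\begin{proof}
\underline{1. Local conservation laws.} Let
\[
B_k(V)=\Im\int(\nabla V\cdot\nabla\chi)\,\overline{L^kV}.
\]
If $V\in W^{2,3/2}_{loc}$, then integration by parts gives
\begin{equation}\label{cons}
B_k(V)+b\sigma\la\chi V,L^kV\ra=\Im\la\chi\calA_\sigma V,L^kV\ra,
\end{equation}
because $\chi$ and the potential are radial. The nonlinearity does not contribute, since
\[
\Im\big(F(P)\bar P\big)=0,\qquad \Im\big(F(P)\overline{LP}\big)=\frac{\pa_\varphi|P|^{p+1}}{p+1}.
\]
Hence $\Gamma_k=bsM_k+B_k(P)$.

\underline{2. Reduction to a localized source.} Split $f=f_1+f_2$, with $f_1=f\mathbf 1_{\{d\le1.1/b\}}$, and let $P_1=G_0f_1$. By Proposition \ref{projected}, $\|f_2\|_{L^{3/2}}\lesssim e^{-3\beta/b}$. We have
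\[
P-P_1=G_sf_2+(G_s-G_0)f_1,\qquad \calA_0(P-P_1)=f_2-ibsP,
\]
and $s\le e^{-3\beta/b}$. Both $P$ and $P_1$ are bounded in $X$, and $w=e^{\beta/b}$ within distance $2$ of the annulus $K=\{1.2\le b|x|\le1.25\}$. So \eqref{local} and \eqref{rough} give
\[
\|P\|_{H^1(K)}+\|P_1\|_{H^1(K)}\lesssim b^{-C}e^{-\beta/b},\qquad \|P-P_1\|_{H^1(K)}\lesssim b^{-C}e^{-3\beta/b}.
\]
Since $4\beta>\pi$, it follows that
\[
|B_k(P)-B_k(P_1)|\lesssim b^{-C}e^{-4\beta/b}\ll be^{-\pi/b}.
\]

\underline{3. The leading flux.} The cutoff $\chi$ equals $1$ on the support of $f_1$. Thus \eqref{cons}, with $\sigma=0$, gives $B_k(P_1)=-\Im\la L^kG_0f_1,f_1\ra$. On the set $\{d\le1.1/b\}$ we have $w^2=e^{1.5d}$. By H\"older's inequality there, and by the decay of $f_0$ elsewhere,
\[
\int e^{1.3d}|f_1-f_0|\lesssim\delta\le b .
\]
The conclusion now follows from Lemma \ref{kernel}.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

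\begin{proof}
\underline{1. Choice of $(b,\mu,R)$.} Set $\widetilde\Gamma=\Gamma_1-\frac{M_1}{M_0}\Gamma_0$. The terms $bsM_k$ cancel in this combination. Lemmas \ref{polygon} and \ref{flux}, together with \eqref{sizes} and \eqref{MJ}, give
\begin{align}
\Gamma_0&=(1+o(1))N\|Q\|_{L^2}^2\,bs-(1+o(1))\,\mathcal F,\label{G0}\\
\widetilde\Gamma&=-\mathcal FR\Big((1+o(1))\frac\pi2\mu+(1+o(1))\,a_N\eta\Big),\label{G1}
\end{align}
where
\[
\mathcal F=\tfrac14N\kappa^2I_0(2R)e^{-\pi/b}=e^{-(\pi+o(1))/b}.
\]
We examine the signs on the faces of \eqref{box}.
\begin{itemize}
\item By \eqref{G0}, $\Gamma_0>0$ when $s=e^{-3/b}$, and $\Gamma_0<0$ when $s=e^{-3.2/b}$.
\item By \eqref{G1} and \eqref{sizes}, $\widetilde\Gamma<0$ when $\mu=0$, and $\widetilde\Gamma>0$ when $\mu=-b^{1/N}$.
\item By Lemma \ref{force}, $c_1$ has the sign of $1-e^{\mp2\sin(\pi/N)}$ when $R=R_b\pm1$.
\end{itemize}
In the coordinates $(b,\mu b^{-1/N},R-R_b)$, the set \eqref{box} is a product of intervals. The Poincar\'e--Miranda theorem provides an interior point at which $\Gamma_0=\widetilde\Gamma=c_1=0$. In particular $\mu<0$ there. The laws \eqref{law1}--\eqref{law3} follow from \eqref{G0}, Lemma \ref{force} and \eqref{G1}, respectively.

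\underline{2. Vanishing of the multipliers.} At this point $\Gamma_1=0$ as well. We now evaluate $\Gamma_0$ and $\Gamma_1$ from their definitions. We use $c_1=0$ and $\pa_\varphi Q_0=R\pa_2Q_0$, and in the term containing $v$ we move $\pa_\varphi$ onto $Z_l$. This gives
\[
\Gamma_0=Nc_0\|Q\|_{L^4}^4+o(|c|),\qquad R^{-1}\Gamma_1=Nc_2\|Q\pa_2Q\|_{L^2}^2+o(|c|).
\]
Hence $c=0$ and $P=G_sF(P)$. The symmetric function $\Phi=e^{-ib|x|^2/4}P$ solves \eqref{profile} and satisfies \eqref{shape}. It is $C^2$ by elliptic regularity, and
\begin{equation}\label{duh}
\Phi=i\int_0^\infty e^{-i\tau+bs\tau}S(\tau)F(\Phi)\,d\tau .
\end{equation}

\underline{3. Finite energy.} Write $\Delta_hg=g(\cdot+h)-g$, and let $n(\varrho)=\sup_{|h|\le\varrho}\|\Delta_h\Phi\|_{L^4}$ for $\varrho\le1$. By \eqref{group}, $\Delta_hS(\tau)=S(\tau)\Delta_{h'}$ with $|h'|\le|h|$. So \eqref{disp} and \eqref{duh} give
\[
n(\varrho)\lesssim b^{-1}\sup_{|h|\le\varrho}\|\Delta_hF(\Phi)\|_{L^{4/3}}\lesssim C_b\,\varrho+b^{-1}e^{-2\beta/b}\,n(\varrho).
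\]
In the second inequality we used that $\Phi$ is $C^1$ for the region $|x|\le2/b$. For the remaining region we used $\||\Phi|^{p-1}\|_{L^2(|x|>1.5/b)}\lesssim e^{-2\beta/b}$. The last term can be absorbed. Therefore $\Phi\in W^{1,4}\subset L^\infty$, and $\nabla F(\Phi)\in L^{4/3}$.

Next, $\nabla S(\tau)g=e^{-b\tau}O_{-b\mu\tau}S(\tau)\nabla g$. Expanding the square and using \eqref{disp} with $q=4$, we have
\[
\Big\|\int_j^{j+1}S(\tau)h(\tau)\,d\tau\Big\|_{L^2}\lesssim\sup_{[j,j+1]}\|h\|_{L^{4/3}} .
\]
Differentiating \eqref{duh}, we conclude that
\[
\|\nabla\Phi\|_{L^2}\lesssim\sum_{j\ge0}e^{-b(1-s)j}\|\nabla F(\Phi)\|_{L^{4/3}}<\infty .\qedhere
\]
\end{proof}

\section{Blowup from compactly supported data}\label{sec7}

The idea of removing the tail of a profile through stability of finite codimension was used for radial self-similar profiles in \cite{Li}. Here the time-$\tau$ map of the renormalized flow suffices. From now on, constants may depend on $s$.

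\begin{proof}[Proof of Theorem \ref{thm2}]
\underline{1. The renormalized flow.} Let $\calE=\{v\in L^4:\nabla v\in L^2\}$, viewed as a real Banach space. It is reflexive, it embeds in $L^q$ for $4\le q<\infty$, and it contains $C_c^\infty$ as a dense subspace. Since
\[
\|e^{it\Delta}v-v\|_{H^1}\lesssim(1+|t|^{1/2})\|\nabla v\|_{L^2},
\]
the free flow is bounded on $\calE$, uniformly for $t\in[0,T]$. It is also strongly continuous there. By H\"older's inequality, $F:\calE\to W^{1,4/3}$ is $C^1$. Recall the Strichartz estimate \cite{Caz}
\begin{equation}\label{str}
\Big\|\int_0^te^{i(t-t')\Delta}h\,dt'\Big\|_{L^\infty_tH^1}\lesssim\|h\|_{L_t^{4/3}W^{1,4/3}} .
\end{equation}
By contraction, \eqref{NLS} is locally well posed in $C_t\calE$, with a $C^1$ flow map, and $u-e^{it\Delta}u_0\in C_tH^1$. In particular, data in $H^1$ give the usual $H^1$ solution.

With $\lambda=e^{-b\tau}$ and $t(\tau)$ as in \eqref{group}, put
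\[
\mathcal D_\tau v=\lambda^{\frac2{p-1}+\frac ib}\,v(\lambda O_{-\mu\log\lambda}\,\cdot),\qquad \Sigma_\tau(u_0)=\mathcal D_\tau u(t(\tau)).
\]
By the symmetries of \eqref{NLS}, $\Sigma_\tau$ is a local semiflow on $\calE$. The solution $u_*$ belongs to $C([0,T);\calE)$, so $\Sigma_\tau(\Phi)=\Phi$. Each $\Sigma_\tau$ is defined and $C^1$ near $\Phi$. Moreover $\|\mathcal D_\tau\|_{\calE\to\calE}\le\lambda^{\frac12-s}$. We fix $\tau_1$ so large that $\|\mathcal D_{\tau_1}e^{it_1\Delta}\|_{\calE\to\calE}\le\frac12$, where $t_1=t(\tau_1)$.

\underline{2. Compactness.} We claim that $\Sigma_{\tau_1}'(\Phi)-\mathcal D_{\tau_1}e^{it_1\Delta}$ is compact. Let $v_n\rightharpoonup0$ in $\calE$, and set $y_n=e^{it\Delta}v_n$. For each $t$, Rellich's theorem gives $y_n(t)\to0$ in $L^4_{loc}$. By local smoothing \cite{CS}, $\nabla y_n$ is bounded in $L^2([0,t_1];H^{1/2}_{loc})$. By interpolation, $\nabla y_n\to0$ in $L^2([0,t_1];L^2_{loc})$.

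On $[0,t_1]$, the coefficient $F'(u_*)$ is bounded in $L^2\cap L^4$, and its gradient is bounded in $L^2$. Their tails at spatial infinity are uniformly small. Therefore $F'(u_*)y_n\to0$ in $L^{4/3}_tW^{1,4/3}$. The solution of the linearized equation with datum $v_n$ differs from $y_n$ by the solution with zero datum and source $F'(u_*)y_n$. Applying \eqref{str} on finitely many short intervals, we see that this difference tends to $0$ in $L^\infty_tH^1$. This proves the claim.

\underline{3. Stable manifold.} The essential spectral radius of $\Sigma_{\tau_1}'(\Phi)$ is thus at most $\frac12$. Choose $\varrho\in(\frac12,1)$ such that the circle $|z|=\varrho$ avoids the spectrum. This circle gives a spectral splitting $\calE=\calE_-\oplus\calE_+$ with $\dim\calE_+<\infty$. We apply the stable manifold theorem for $C^1$ maps with a spectral gap \cite[\S5]{HPS}. It provides a continuous map $h$ from a neighborhood of $0$ in $\calE_-$ to $\calE_+$, with $h(v)=o(\|v\|_\calE)$, such that all iterates of $\Phi+v+h(v)$ are defined and
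\[
\big\|\Sigma_{\tau_1}^n(\Phi+v+h(v))-\Phi\big\|_\calE=O(\varrho^n).
\]

\underline{4. Choice of the datum.} By density, $\calE_-$ has a complement contained in $C_c^\infty$. Write it as $\{e+Je:e\in\calE_+\}$, with $J:\calE_+\to\calE_-$ linear. Approximate $\Phi$ by a function in $C_c^\infty$, and correct it by an element of this complement. We obtain $\psi\in C_c^\infty$ such that $v_0=\psi-\Phi$ lies in $\calE_-$ and is as small as we wish.

The map $e\mapsto h(v_0+Je)$ sends the ball $\{\|e\|_\calE\le\|v_0\|_\calE\}$ of $\calE_+$ into itself. By Brouwer's theorem it has a fixed point $e$. Then $u_0=\psi+e+Je$ belongs to $C_c^\infty$ and lies on the stable manifold. Since the flow is Lipschitz near $\Phi$, uniformly for $\tau\in[0,\tau_1]$, the solution exists on $[0,T)$. The remainder $\varepsilon=\Sigma_\tau(u_0)-\Phi$ satisfies $\|\varepsilon\|_\calE=O(\lambda^\gamma)$, with $\gamma=|\log\varrho|/(b\tau_1)$.

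Consequently $\|\nabla u(t)\|_{L^2}=(\|\nabla\Phi\|_{L^2}+O(\lambda^\gamma))\lambda^{s-1}$. Finally, $|\Phi|$ is not radial by \eqref{shape}, and $\mu\log\lambda\to+\infty$ as $t\to T$. This gives the statement on the limit points.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BMR} Y. Bahri, Y. Martel, P. Rapha\"el, \textit{Self-similar blow-up profiles for slightly supercritical nonlinear Schr\"odinger equations}, Ann. Henri Poincar\'e 22 (2021).

\bibitem{BT} Z. Bradshaw, T.-P. Tsai, \textit{Rotationally corrected scaling invariant solutions to the Navier--Stokes equations}, Comm. Partial Differential Equations 42 (2017).

\bibitem{BCGS} K. Buck, A. Carballeira, J. G\'omez-Serrano, J. Shi, \textit{Blow-up for energy supercritical defocusing nonlinear Schr\"odinger equations in dimensions three, four and five}, arXiv:2609.23685.

\bibitem{BCR} C. J. Budd, S. Chen, R. D. Russell, \textit{New self-similar solutions of the nonlinear Schr\"odinger equation with moving mesh computations}, J. Comput. Phys. 152 (1999).

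\bibitem{Caz} T. Cazenave, \textit{Semilinear Schr\"odinger equations}, Courant Lecture Notes 10, AMS, 2003.

\bibitem{CGNT} S.-M. Chang, S. Gustafson, K. Nakanishi, T.-P. Tsai, \textit{Spectra of linearized operators for NLS solitary waves}, SIAM J. Math. Anal. 39 (2007/08).

\bibitem{Ch} M. W. Choptuik, \textit{Universality and scaling in gravitational collapse of a massless scalar field}, Phys. Rev. Lett. 70 (1993).

\bibitem{CS} P. Constantin, J.-C. Saut, \textit{Local smoothing properties of dispersive equations}, J. Amer. Math. Soc. 1 (1988).

\bibitem{DF} J. Dahne, J.-L. Figueras, \textit{Self-similar singular solutions to the nonlinear Schr\"odinger and the complex Ginzburg--Landau equations}, preprint, 2024.

\bibitem{DK} A. S. Desyatnikov, Yu. S. Kivshar, \textit{Rotating optical soliton clusters}, Phys. Rev. Lett. 88 (2002).

\bibitem{DL} R. Donninger, L. Lichtnecker, \textit{Self-similar blowup for mass supercritical Schr\"odinger equations}, preprint.

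\bibitem{DS} R. Donninger, B. Sch\"orkhuber, \textit{Self-similar blowup for the cubic Schr\"odinger equation}, preprint, 2024.

\bibitem{EF} J. Eggers, M. A. Fontelos, \textit{The role of self-similarity in singularities of partial differential equations}, Nonlinearity 22 (2009).

\bibitem{FW} A. Floer, A. Weinstein, \textit{Nonspreading wave packets for the cubic Schr\"odinger equation with a bounded potential}, J. Funct. Anal. 69 (1986).

\bibitem{GK} Y. Giga, R. V. Kohn, \textit{Asymptotically self-similar blow-up of semilinear heat equations}, Comm. Pure Appl. Math. 38 (1985).

\bibitem{HPS} M. W. Hirsch, C. C. Pugh, M. Shub, \textit{Invariant manifolds}, Lecture Notes in Math. 583, Springer, 1977.

\bibitem{KL} N. Kopell, M. Landman, \textit{Spatial structure of the focusing singularity of the nonlinear Schr\"odinger equation: a geometrical analysis}, SIAM J. Appl. Math. 55 (1995).

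\bibitem{Kw} M. K. Kwong, \textit{Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\RR^n$}, Arch. Rational Mech. Anal. 105 (1989).

\bibitem{Li} Z. Li, \textit{On stability of self-similar blowup for mass supercritical NLS}, preprint, 2023.

\bibitem{MaR} Y. Martel, P. Rapha\"el, \textit{Strongly interacting blow up bubbles for the mass critical nonlinear Schr\"odinger equation}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).

\bibitem{MeR} F. Merle, P. Rapha\"el, \textit{On a sharp lower bound on the blow-up rate for the $L^2$ critical nonlinear Schr\"odinger equation}, J. Amer. Math. Soc. 19 (2006).

\bibitem{MRS} F. Merle, P. Rapha\"el, J. Szeftel, \textit{Stable self-similar blow-up dynamics for slightly $L^2$ super-critical NLS equations}, Geom. Funct. Anal. 20 (2010).

\bibitem{RT} M. Reiterer, E. Trubowitz, \textit{Choptuik's critical spacetime exists}, Comm. Math. Phys. 368 (2019).

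\bibitem{RK} V. Rottsch\"afer, T. J. Kaper, \textit{Geometric theory for multi-bump, self-similar, blowup solutions of the cubic nonlinear Schr\"odinger equation}, Nonlinearity 16 (2003).

\bibitem{SS} C. Sulem, P.-L. Sulem, \textit{The nonlinear Schr\"odinger equation: self-focusing and wave collapse}, Springer, 1999.

\bibitem{Tao} T. Tao, \textit{Finite time blowup for a supercritical defocusing nonlinear Schr\"odinger system}, Anal. PDE 11 (2018).

\bibitem{WY} J. Wei, S. Yan, \textit{Infinitely many positive solutions for the nonlinear Schr\"odinger equations in $\RR^N$}, Calc. Var. Partial Differential Equations 37 (2010).

\bibitem{We} M. I. Weinstein, \textit{Modulational stability of ground states of nonlinear Schr\"odinger equations}, SIAM J. Math. Anal. 16 (1985).

\end{thebibliography}
\end{document}
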